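\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textit{\roman{enumi}.)}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\HC}{\mathsf{HC}}
\newcommand{\Pic}{\mathsf{Pic}}
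\newcommand{\id}{\mathsf{id}}
\newcommand{\pr}{\mathrm{pr}}

\title{Morita Equivalence of Poisson Manifolds\\
and Stable Isomorphism of Star Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the relation between star products which corresponds to
Xu's Morita equivalence of Poisson manifolds. Two integrable Poisson
manifolds are Morita equivalent if and only if their Kontsevich star
products are stably isomorphic, with bundles of Weyl algebras in the
role of the compact operators. More generally, all star products on all
Poisson manifolds are classified up to stable isomorphism by the Morita
classes of their formal Poisson structures. As a consequence, the
quantizations of Morita equivalent Poisson manifolds have monoidally
equivalent categories of Harish-Chandra bimodules. The equivalence
respects completely positive inner products and proper group actions,
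and so identifies the diagonal parts of the covariant strong Picard
groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Deformation quantization meets Morita equivalence in three forms: for
Poisson manifolds, where it was defined by Xu \cite{Xu91} through dual
pairs, for star product algebras, and for $C^*$-algebras. In the
introduction to their work on the covariant strong Picard groupoid,
Jansen and Waldmann \cite{JW} record the expectation that the second
theory quantizes the first, and that all three are related, see also
\cite{Landsman}. The most direct reading of this expectation is false.
Morita equivalent star products live on diffeomorphic manifolds, whereas
in Xu's sense every simply connected symplectic manifold is equivalent
to a point.

The closest results concern a fixed manifold. Bursztyn, Dolgushev and
Waldmann \cite{BDW} proved that star products are Morita equivalent
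precisely when their Kontsevich classes differ by a diffeomorphism and
an integral gauge transformation. Bursztyn, Ortiz and Waldmann
\cite{BOW} interpreted such gauge transformations as formal dual pairs.
In their theorem the Poisson tensor is multiplied by the deformation
parameter, so the underlying classical dual pair is a self-equivalence
of the zero Poisson structure. This leaves open what a Morita
equivalence between two given Poisson manifolds $P_1$ and $P_2$ says
about their quantizations $A_1$ and $A_2$, and whether it can be
recognized from them.

We answer both questions. The model is the theorem of Brown, Green and
Rieffel \cite{BGR}: $\sigma$-unital $C^*$-algebras are strongly Morita
equivalent if and only if they become isomorphic after tensoring with
the compact operators. For a star product $\star$ let $\cJ(\star)$ be
the algebra bundle of its infinite jets with its flat connection, and
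for a symplectic vector bundle $W$ let $\cW(W)$ be its Weyl algebra
bundle. We call $\star_1$ and $\star_2$ \emph{stably isomorphic} if
\begin{equation}\label{eq:introstable}
 f_1^*\cJ(\star_1)\otimes\cW(W_1)\;\cong\;
 f_2^*\cJ(\star_2)\otimes\cW(W_2)
\end{equation}
for some surjective submersions $f_i\colon B\to P_i$ with 1-connected
fibres. The isomorphism has to match the connections up to inner
derivations and the curvatures up to a scalar form. Our first result,
Theorem~\ref{thm:stable}, is that \emph{two star products are stably
isomorphic if and only if their Kontsevich classes are Morita
equivalent}. No regularity or integrability is assumed, and $P_1$ and
$P_2$ may have different dimensions. For integrable Poisson manifolds
this characterizes Xu's equivalence in terms of the quantizations.

Our second result concerns the algebras $A_i$ themselves. Let $\HC(A_i)$
be the category of $A_i$-bimodules which deform vector bundles on $P_i$.
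Theorem~\ref{thm:monoidal} states that \emph{every Morita equivalence of
Poisson manifolds gives a monoidal equivalence}
\begin{equation}\label{eq:intromonoidal}
 (\HC(A_1),\otimes_{A_1})\;\simeq\;(\HC(A_2),\otimes_{A_2}).
\end{equation}
Thus Xu's equivalence preserves bimodules, although it does not preserve
modules. In Theorem~\ref{thm:strong} we add the positivity and the
covariance of \cite{JW}.

Several ideas come from elsewhere. Families of star products with inner
curvature are due to Kontsevich \cite{Ko01}. \v{S}evera \cite{Severa}
used them to quantize formal deformations of regular Dirac structures,
and we adopt his terminology. We take the fibres to be formal discs, as
do Fedosov \cite{Fedosov} and Cattaneo, Felder and Tomassini \cite{CFT},
and we allow poles in the gauge transformations. The splitting in
Lemma~\ref{lem:split} is a version for families of Weinstein's theorem
\cite{Weinstein}, compare \cite{FM17}. Removing a Weyl factor from a
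bimodule by passing to a centralizer is the method of Losev
\cite{Losev}. Monoidal equivalence of bimodule categories was studied
for rings by Takeuchi \cite{Takeuchi}. Finally,
\eqref{eq:intromonoidal} agrees with what shifted symplectic geometry
suggests: the quotient stack of a symplectic groupoid is 1-shifted
symplectic \cite{Safronov}, and algebraic stacks of this kind are
quantized by monoidal categories \cite{CPTVV}. That theory is not used
here. The new geometric step is Proposition~\ref{prop:classical}, which
converts a Morita equivalence into an isomorphism. Isomorphisms can then
be quantized without obstruction.

Section~\ref{sec:prelim} fixes the notion of Morita equivalence.
Section~\ref{sec:classical} contains the classical form of
\eqref{eq:introstable}, and Section~\ref{sec:quantum} its quantization.
Section~\ref{sec:HC} treats bimodules and Picard groups.
Section~\ref{sec:examples} gives examples.

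\section{Preliminary results}\label{sec:prelim}

Manifolds are connected, Hausdorff and second countable, and 1-connected
means connected and simply connected. Let $\lambda$ be a real formal
parameter and put $\nu=\mathrm{i}\lambda$. Geometric data, such as
Poisson tensors, forms, connections and maps, may be power series in
$\lambda$ with complex coefficients, but their term of order zero is
always real. We call them \textbf{real} if all terms are real. Star
products are unital and bidifferential, with commutator
$\nu\{\cdot,\cdot\}+O(\lambda^2)$. A symplectic form $\sigma$ defines a
bracket by $\iota_{\{f,\cdot\}}\sigma=df$.

\subsection{Formal maps and Dirac structures}

For a real vector bundle $E\to B$ let $\cO_E$ be the algebra of complex
formal power series in $\lambda$ and in the linear fibre coordinates
$y$, with smooth coefficients on $B$. We regard it as the algebra of
functions on the formal neighbourhood $\hat E$ of the zero section. The
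ideal generated by $y$ and $\lambda$ is denoted by $\fm$. A manifold is
the case $E=0$. A \textbf{formal map} $\hat E\to\hat E'$ is given in
coordinates by such series and reduces modulo $\fm$ to a smooth map of
the zero sections. A \textbf{fibre map} between two bundles over $B$ is
a formal map commuting with the projections to $B$. Its \textbf{linear
part} is its fibre derivative at $y=\lambda=0$. A fibre map with
invertible linear part is invertible. A \textbf{formal diffeomorphism}
of $B$ is a formal map $B\to B$ equal to the identity modulo $\lambda$.

Of Dirac geometry we mainly need the linear algebra, which is the same
over $\cO_E$ as over smooth functions. Let $L$ be a Lagrangian subbundle
of $T\oplus T^*$. A formal map $h$ is \textbf{transverse} to $L$ if the
image of $dh$ and the vector parts of $L$ span the tangent bundle along
$h$. This can be tested modulo $\fm$. For such $h$ and for a two-form
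$\beta$ one has the Lagrangian subbundles
\[
 h^!L=\{(v,h^*\xi)\mid (dh(v),\xi)\in L\},\qquad
 e^\beta L=\{(v,\xi+\iota_v\beta)\mid (v,\xi)\in L\}.
\]
If $h$ and $hk$ are transverse to $L$, then $k$ is transverse to $h^!L$,
and
\begin{equation}\label{eq:rules}
 (hk)^!L=k^!h^!L,\qquad h^!e^\beta L=e^{h^*\beta}h^!L.
\end{equation}
For a formal Poisson structure $\pi$ we write $L_\pi$ for its graph,
which is spanned by the pairs $(\{f,\cdot\},df)$. In our normalization
the term of order zero of $\pi$ is the Poisson structure to be
quantized.

\subsection{Morita equivalence of formal Poisson structures}

\begin{definition}\label{def:morita}
A Morita equivalence between formal Poisson manifolds $(P_1,\pi_1)$ and
$(P_2,\pi_2)$ consists of a manifold $B$, surjective submersions
$f_i\colon B\to P_i$ with 1-connected fibres, a formal diffeomorphism
$\psi$ of $B$ and a closed form $\omega\in\Omega^2(B)[[\lambda]]$ such
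that
\begin{equation}\label{eq:morita}
 f_1^!L_{\pi_1}=e^\omega\,(f_2\psi)^!L_{\pi_2}.
\end{equation}
\end{definition}

If the $\pi_i$ do not depend on $\lambda$, we may set $\lambda=0$ in
\eqref{eq:morita}, so that $\psi=\id$. This is the familiar description
of dual pairs by Dirac structures \cite{BR,FM18}, without the
requirement that $\omega$ be non-degenerate. We recall why it extends
Xu's notion. A Poisson manifold will be called \textbf{integrable} if it
has a Hausdorff symplectic groupoid with 1-connected source fibres.

\begin{proposition}\label{prop:Xu}
\begin{enumerate}
\item Every equivalence bimodule in the sense of \cite{Xu91}, and every
formal equivalence bimodule in the sense of \cite{BOW}, gives a Morita
equivalence as in Definition~\ref{def:morita}.
\item Integrable Poisson manifolds which are equivalent as in
Definition~\ref{def:morita} are Morita equivalent in the sense of Xu.
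\end{enumerate}
\end{proposition}

\begin{proof}
For the first part, $(B,\omega)$ is symplectic, $J_1\colon B\to P_1$ is
Poisson, $J_2\colon B\to P_2$ is anti-Poisson, and the fibres are
symplectically orthogonal. Hence $J_1^!L_{\pi_1}$ is spanned by the
pairs
\[
 \big(\{J_1^*h_1+J_2^*h_2,\cdot\},\;J_1^*dh_1\big).
\]
Applying $e^{-\omega}$ changes the covector into $-J_2^*dh_2$, and the
resulting pairs span $J_2^!L_{\pi_2}$. A formal deformation of a
surjective submersion is its composite with a formal diffeomorphism
\cite[Lem.~2.1]{BOW}. So we can arrange that $J_1=f_1$ and
$J_2=f_2\psi$.

For the second part, let $\Sigma_i$ be the symplectic groupoid of $P_i$
with 1-connected source fibres. Its pull-back along $f_i$ is a
presymplectic groupoid which integrates $f_i^!L_{\pi_i}$ and again has
1-connected source fibres. Such integrations are unique \cite{BCWZ}, so
the two pull-backs are isomorphic after a gauge transformation by
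$\omega$. Pull-backs and gauge transformations are Morita equivalences
of quasi-symplectic groupoids, and between symplectic groupoids this
notion is symplectic Morita equivalence \cite[Sect.~4]{Xu04}. Thus
$\Sigma_1$ and $\Sigma_2$ are Morita equivalent, and by \cite{Xu91} so
are $P_1$ and $P_2$.
\end{proof}

\subsection{A Taylor formula}

The following standard fact will be used once for Poisson algebras and
once for bimodules.

\begin{lemma}\label{lem:taylor}
Let $M$ be a complex vector space with a complete filtration
$M=M_{(0)}\supseteq M_{(1)}\supseteq\cdots$. Let $w^1,\dots,w^r$ be
commuting operators which raise the filtration, and let
$\partial_1,\dots,\partial_r$ be commuting continuous operators with
$[\partial_i,w^j]=\delta_i^j$. Put $M^0=\bigcap_i\ker\partial_i$. Then
$\Pi=\sum_\alpha(-w)^\alpha\partial^\alpha/\alpha!$ is a projection onto
$M^0$, and every $m\in M$ has a unique expansion
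$m=\sum_\alpha w^\alpha m_\alpha$ with $m_\alpha\in M^0$.
\end{lemma}

\begin{proof}
The series converge because $w^\alpha M\subseteq M_{(|\alpha|)}$. The
commutation relations give $\partial_i\Pi=0=\Pi w^i$, which forces
$m_\alpha=\Pi\partial^\alpha m/\alpha!$. The binomial formula gives
$\sum_\alpha w^\alpha\Pi\partial^\alpha/\alpha!=\id$.
\end{proof}

The operator $\Pi$ is unchanged by linear substitutions of the $w^i$.
The lemma therefore also applies when they are the fibre coordinates of
a vector bundle.

\section{Hamiltonian families}\label{sec:classical}

In this section we show that a Morita equivalence becomes an isomorphism
once the two Poisson manifolds are replaced by their jet bundles and
symplectic directions are added.

\subsection{Definitions and first properties}

\begin{definition}
A Hamiltonian family $\fF$ on a vector bundle $E\to B$ consists of a
fibrewise Poisson bracket on $\cO_E$, a connection $D$ and a form
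$F\in\Omega^2(B,\cO_E)$. Locally $D=d+A$, where $A$ is a one-form with
values in fibrewise vector fields. We require that $D$ be a derivation
of the bracket and that
\[
 D^2=\{F,\cdot\},\qquad DF=0.
\]
\end{definition}

Families can be pulled back along smooth maps and transported by
invertible fibre maps $\varphi$. For $a\in\Omega^1(B,\cO_E)$ and a
closed form $\omega\in\Omega^2(B)[[\lambda]]$ we obtain a new family
$\fF^a+\omega$ with the same bracket and with
\[
 D^a=D+\{a,\cdot\},\qquad F^a+\omega=F+Da+\tfrac12\{a,a\}+\omega .
\]
An \textbf{isomorphism} $\fF\to\fF'$ is a triple $(\varphi,a,\omega)$
such that $\varphi$ transports $\fF^a+\omega$ to $\fF'$.

Two constructions will be needed. First, let $(W,\sigma)$ be a real
symplectic vector bundle with a symplectic connection $\nabla$ and fibre
coordinates $w$. Then $\nabla^2=\{F_W,\cdot\}$ for a unique two-form
$F_W$ quadratic in $w$, and $\nabla F_W=0$. Adding the brackets, the
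connections and the two-forms gives a family $\fF\times W$ on
$E\oplus W$.

Second, let $(P,\pi)$ be a formal Poisson manifold. The exponential map
of a torsion-free connection identifies $\cO_{TP}$ with the sections of
the bundle of infinite jets. The prolonged bracket, the canonical flat
connection of the jet bundle and $F=0$ form the \textbf{jet family}
$\fJ(\pi)$. Its parallel sections are the jets $j(h)=\exp^*h$ of
functions $h$ on $P$.

A family is encoded by the Lagrangian subbundle $L_\fF$ over $\hat E$
spanned by
\begin{equation}\label{eq:u}
 u(X,f)=\big(D_X+\{f,\cdot\},\;\iota_XF+df-Df\big),
\end{equation}
where $X$ is a vector field on $B$ and $f\in\cO_E$. Here $d$ is the
differential of the total space. This is the coupling Dirac structure of
the family, see \cite{Vorobjev,Severa}.

\begin{lemma}\label{lem:dirac}
The subbundle $L_\fF$ determines $\fF$. Moreover,
\begin{equation}\label{eq:diracrules}
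 L_{\fF^a+\omega}=e^{da+\omega}L_\fF,\qquad
 L_{\fF\times W}=e^{d\theta_W}\pr^!L_\fF,\qquad
 L_{f^*\fJ(\pi)}=\exp_f^!L_\pi ,
\end{equation}
where $\theta_W=\frac12\sigma_{ij}w^i(dw^j-\nabla w^j)$ and where
$\exp_f\colon\widehat{f^*TP}\to P$ is the exponential map along a smooth
map $f\colon B\to P$.
\end{lemma}

\begin{proof}
The elements of $L_\fF$ with vertical vector part are spanned by the
$u(0,f)$. They determine $D$ and the bracket, and then $u(X,0)$
determines $F$. We have
\[
 \iota_{\{f,\cdot\}}da=-\{a,f\},\qquad
 \iota_{D_X}da=\iota_XDa-(d-D)(a(X)).
\]
If $u^a$ denotes \eqref{eq:u} for $\fF^a$, it follows that
\begin{equation}\label{eq:ugauge}
 e^{da}u(X,f)=u^a(X,f-a(X)).
\end{equation}
The effect of $\omega$ is evident, and the first formula follows. The
second is immediate for a trivial bundle with trivial connection. In a
local symplectic frame we have $\nabla=d+\{\Gamma,\cdot\}$ with $\Gamma$
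quadratic in $w$, and $\theta_W=\frac12\sigma_{ij}w^idw^j+\Gamma$. So
the general case follows from the first formula. For the third formula,
the Lagrangian bundle $\exp_f^!L_\pi$ contains all $u(X,\exp_f^*h)$, and
these span the left hand side.
\end{proof}

\subsection{The splitting lemma}

\begin{lemma}\label{lem:split}
Let $\fF$ and $\fG$ be Hamiltonian families on bundles $E$ and $E'$ over
$B$. Let $G\colon\hat E\to\hat E'$ be a fibre map with injective linear
part which is transverse to $L_\fG$ and satisfies $G^!L_\fG=L_\fF$. Then
$\fG\cong\fF\times N$ for a symplectic vector bundle $N$.
\end{lemma}

\begin{proof}
\emph{The normal bundle.} We first work modulo $\fm$. Regard $E$ as a
subbundle of $E'$, let $K$ be its annihilator, and let $\pi$ be the
fibrewise Poisson tensor of $\fG$. We claim that $\pi$ is non-degenerate
on $K$. Let $\xi\in K$ with $\pi^\sharp\xi\in E$. Then $u(0,\xi)$ pulls
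back to an element of $L_\fF$ whose vector is vertical and whose
covector vanishes on vertical vectors. By \eqref{eq:u} this element is
zero. Hence $\pi^\sharp\xi=0$, and $d\xi-D\xi$ annihilates the image of
$dG$. Since $(0,d\xi-D\xi)\in L_\fG$, it also annihilates the vector
parts of $L_\fG$. Transversality now gives $\xi=0$.

It follows that $N=\pi^\sharp K$ is a symplectic complement of $E$. We
transport $\fG$ by the invertible fibre map $(y,w)\mapsto G(y)+w$. Then
$E'=E\oplus N$, the map $G$ is the inclusion of $\{w=0\}$, and
\[
 \{y,w\}\equiv0,\qquad\{w^i,w^j\}\equiv\sigma^{ij}\pmod\fm
\]
with an invertible matrix $\sigma^{ij}$ of functions on $B$.

\emph{The bracket.} Give $y$, $w$ and $\lambda$ degree one. Suppose that
$\{w^i,w^j\}\equiv\sigma^{ij}+c^{ij}$ modulo $\fm^{k+1}$, with $c^{ij}$
homogeneous of degree $k\ge1$. The Jacobi identity in degree $k-1$ says
that the cyclic sum of $\sigma^{lm}\partial c^{ij}/\partial w^m$ over
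$i,j,l$ vanishes. The radial homotopy in the variables $w$ gives
elements $v^i$ of degree $k+1$ in the ideal $(w)$ with
\[
 \sigma^{im}\frac{\partial v^j}{\partial w^m}
 -\sigma^{jm}\frac{\partial v^i}{\partial w^m}=-c^{ij}.
\]
This homotopy does not depend on a frame, so $v$ is defined over all of
$B$. Replacing $w$ by $w+v$ removes the error in degree $k$. In the
limit we have $\{w^i,w^j\}=\sigma^{ij}$.

Let $C$ be the Poisson centralizer of the $w^i$. We apply
Lemma~\ref{lem:taylor} to suitable linear combinations $\partial_i$ of
the derivations $\{w^j,\cdot\}$ and obtain $\cO_{E\oplus N}=C[[w]]$.
After replacing $y$ by $\Pi y$ we have $C=\cO_E$. The bracket is then a
product bracket. All these changes of coordinates are the identity on
$\{w=0\}$.

\emph{The connection.} Choose a symplectic connection $\nabla$ on $N$
and put $b^i=Dw^i-\nabla w^i$. Both connections preserve the brackets of
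the $w^i$, so $\{b^i,w^j\}+\{w^i,b^j\}=0$. The radial homotopy gives a
one-form $a$ with values in $(w)$ such that $\{a,w^i\}=-b^i$. Then
$D^aw=\nabla w$. Consequently $D^a$ preserves $C$, and $F^a-F_N$ takes
values in $C$. Thus $\fG^a=\fF'\times N$ for a family $\fF'$ on $E$.
Since $G^*a=0=G^*\theta_N$, Lemma~\ref{lem:dirac} yields
\[
 L_{\fF'}=G^!L_{\fG^a}=G^!L_\fG=L_\fF ,
\]
and so $\fF'=\fF$.
\end{proof}

\subsection{Morita equivalence as stable isomorphism}

\begin{proposition}\label{prop:classical}
Let $f_i\colon B\to P_i$ be surjective submersions onto formal Poisson
manifolds. There exist $\psi$ and $\omega$ satisfying \eqref{eq:morita}
if and only if there are symplectic vector bundles $W_1$, $W_2$ over $B$
with
\begin{equation}\label{eq:classicalstable}
 f_1^*\fJ(\pi_1)\times W_1\;\cong\;f_2^*\fJ(\pi_2)\times W_2 .
\end{equation}
\end{proposition}

\begin{proof}
Write $\fF_i=f_i^*\fJ(\pi_i)$, $E_i=f_i^*TP_i$ and $e_i=\exp_{f_i}$.

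Assume \eqref{eq:morita} and choose a horizontal distribution for $f_1$.
Lifting the geodesics issuing from $f_1(b)$ horizontally to curves
issuing from $b$ defines a formal map $s\colon\hat E_1\to B$. It is the
identity on the zero section and satisfies $f_1s=e_1$. The formal map
$f_2\psi s$ is a submersion and equals $f_2$ modulo $\fm$. Hence
$f_2\psi s=e_2g$ for a unique fibre map $g\colon\hat E_1\to\hat E_2$,
and $g$ is transverse to $L_{\fF_2}=e_2^!L_{\pi_2}$. Applying $s^!$ to
\eqref{eq:morita} gives
\begin{equation}\label{eq:g}
 L_{\fF_1}=e^{s^*\omega}g^!L_{\fF_2}.
\end{equation}
The radial homotopy along the fibres gives $s^*\omega=\omega+d\theta$,
with a one-form $\theta$ vanishing at $y=0$. Let $\theta_i\,dy^i$ be the
restriction of $\theta$ to the fibres.

We now absorb $d\theta$ into additional symplectic directions. Let
$W_2=E_1\oplus E_1^*$, with fibre coordinates $(q,p)$ and symplectic
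form $dp_i\wedge dq^i$. Consider the fibre map
\[
 G\colon\hat E_1\to\widehat{E_2\oplus W_2},\qquad
 G(y)=\big(g(y),\;q=y,\;p_i=\theta_i(y)\big).
\]
Its linear part is injective. It is transverse to $L_{\fF_2\times W_2}$
because $g$ is transverse to $L_{\fF_2}$. The one-form
\[
 a=G^*\theta_{W_2}-\theta+\tfrac12\,d(y^i\theta_i)
\]
vanishes on vertical vectors, so it belongs to
$\Omega^1(B,\cO_{E_1})$. From \eqref{eq:diracrules} and \eqref{eq:g} we
obtain
\[
 G^!L_{\fF_2\times W_2}
 =e^{d\theta+da}g^!L_{\fF_2}
 =e^{da-\omega}L_{\fF_1}
 =L_{\fF_1^a-\omega}.
\]
Lemma~\ref{lem:split} gives
$\fF_2\times W_2\cong(\fF_1^a-\omega)\times W_1$ for some $W_1$. This
proves \eqref{eq:classicalstable}.

Conversely, let $\varphi$ be the fibre map of an isomorphism
\eqref{eq:classicalstable}. By \eqref{eq:diracrules}, the bundles
$(e_1\pr)^!L_{\pi_1}$ and $(e_2\pr\,\varphi)^!L_{\pi_2}$ differ by a
closed two-form. We pull this relation back along the zero section $z$.
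We have $e_1\pr\,z=f_1$. The map $e_2\pr\,\varphi z$ is a formal
deformation of $f_2$, and so equals $f_2\psi$ for a formal
diffeomorphism $\psi$. This is \eqref{eq:morita}.
\end{proof}

\section{Stable isomorphism of star products}\label{sec:quantum}

\subsection{Tight families}

\begin{definition}
A tight family $\cA$ on $E\to B$ consists of a fibrewise star product
$\star$ on $\cO_E$, a connection $\sD$ and a form
$R\in\nu^{-1}\Omega^2(B,\cO_E)$. Locally $\sD=d+\mathsf{A}$, where
$\mathsf{A}$ takes values in power series of fibrewise differential
operators. We require that $\sD$ be a derivation of $\star$ and that
\[
 \sD^2=[R,\cdot],\qquad\sD R=0 .
\]
\end{definition}

We also write $\cA$ for the algebra $(\cO_E,\star)$. For
$\gamma\in\nu^{-1}\Omega^1(B,\cO_E)$ and a closed two-form $\omega$ on
$B$ we may replace $(\sD,R)$ by
\begin{equation}\label{eq:qgauge}
 \Big(\sD+[\gamma,\cdot],\;
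 R+\sD\gamma+\tfrac12[\gamma,\gamma]+\nu^{-1}\omega\Big).
\end{equation}
Commutators are divisible by $\nu$, so this is again a tight family. An
\textbf{isomorphism} $\cA\to\cA'$ is a triple $(\Phi,\gamma,\omega)$
such that $\Phi$ transports the product $\star$ and the pair
\eqref{eq:qgauge} to $\cA'$. Here $\Phi$ is the composite of a series
$\id+O(\lambda)$ of fibrewise differential operators with the transport
by an invertible fibre map. In accordance with our convention, $\nu R$,
$\nu\gamma$ and $\omega$ are real modulo $\lambda$. Isomorphisms compose
by the rule
\[
 (\Phi',\gamma',\omega')\circ(\Phi,\gamma,\omega)
 =(\Phi'\Phi,\;\gamma+\Phi^{-1}\gamma',\;\omega+\omega').
\]
A family is \textbf{Hermitian} if complex conjugation reverses $\star$
and if $\sD$ and $\nu R$ are real. An isomorphism is Hermitian if
$\Phi$, $\nu\gamma$ and $\omega$ are real.

A star product $\star$ on $P$ prolongs to the jet bundle. With the
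canonical flat connection and $R=0$ this gives a tight family
$\cJ(\star)$ on $TP$. Its isomorphism class depends only on the
equivalence class of $\star$. A symplectic vector bundle $W$ with
symplectic connection gives the \textbf{Weyl family} $\cW(W)$, with the
Weyl--Moyal product, the connection $\nabla$ and $R=\nu^{-1}F_W$. The
completed tensor product $\cA\otimes\cW(W)$ is a tight family on
$E\oplus W$.

\begin{definition}\label{def:stable}
Star products $\star_1$ on $P_1$ and $\star_2$ on $P_2$ are stably
isomorphic if there are surjective submersions $f_i\colon B\to P_i$ with
1-connected fibres, symplectic vector bundles $W_i$ over $B$ and an
isomorphism of tight families
\[
 f_1^*\cJ(\star_1)\otimes\cW(W_1)\;\cong\;
 f_2^*\cJ(\star_2)\otimes\cW(W_2).
\]
\end{definition}

\subsection{Quantization of families}

We use Kontsevich's $L_\infty$-morphism $U=(U_n)_{n\ge1}$ from
polyvector fields to polydifferential operators on the formal disc
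\cite{Ko03}. It is equivariant under linear maps, $U_1$ is the
Hochschild--Kostant--Rosenberg quasi-isomorphism, and for $n\ge2$ the
map $U_n$ vanishes if one argument is a linear vector field. Moreover,
$U_n$ is a sum over directed graphs without loops or repeated edges,
with $n$ aerial vertices and one ground vertex for each argument of the
operator. The weight of a graph is the integral of a product of angle
forms, one for each edge, over a configuration space of the upper
half-plane.

Let $\fF$ be a Hamiltonian family with fibrewise Poisson tensor $\pi$.
In a local trivialization its axioms say that
\[
 \alpha=\nu\pi+A\pm\nu^{-1}F
\]
is a Maurer--Cartan element among the forms with values in polyvector
fields. The axioms of a tight family are the corresponding equation for
polydifferential operators, see \cite[Sect.~4]{Severa}. The signs depend
on conventions and play no role below. Assign to $\lambda^k$ times a
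$q$-form the \textbf{level} $k+q$. All terms of $\alpha$ have level at
least one. Hence $\sum_nU_n(\alpha,\dots,\alpha)/n!$ converges and
defines a tight family $\sQ(\fF)$, with
\begin{align*}
 f\star g&=fg+\sum_{n\ge1}\frac{\nu^n}{n!}\,U_n(\pi^n)(f,g),
 \qquad
 \mathsf{A}=\sum_{n\ge0}\frac{\nu^n}{n!}\,U_{n+1}(A,\pi^n),\\
 R&=\sum_{n\ge0}\frac{\nu^n}{n!}
 \Big(\nu^{-1}U_{n+1}(F,\pi^n)\pm\tfrac12U_{n+2}(A,A,\pi^n)\Big).
\end{align*}
Here $\pi^n$ stands for $n$ arguments equal to $\pi$. A change of
trivialization acts linearly and adds a linear vector field to $A$, so
$\sQ(\fF)$ is globally defined. Modulo $\lambda$ we have $\sD\equiv D$
and $\nu R\equiv F$.

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item $\sQ$ commutes with pull-backs and with linear bundle
isomorphisms. Adding a closed form $\omega$ to $F$ adds $\nu^{-1}\omega$
to $R$.
\item $\sQ(\fF\times W)=\sQ(\fF)\otimes\cW(W)$.
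\item If $\fF$ is real, then $\sQ(\fF)$ is Hermitian.
\end{enumerate}
\end{lemma}

\begin{proof}
A graph with at least two aerial vertices, one of them isolated, has
weight zero. A vertex carrying $\omega$ must be isolated. The rest of
the first part is clear.

For the second part we use a symplectic frame of $W$. The connection
form of $W$ is linear and contributes only through $U_1$. In a graph
with a non-zero operator, no edge joins a vertex carrying data of $\fF$
to one carrying data of $W$. Also, no edge ends at the constant Poisson
tensor $\pi_W$. So the two edges leaving a vertex $\pi_W$ have distinct
targets among the ground vertices and the vertices carrying $F_W$. In
$\mathsf{A}$ and in $R$ there is at most one such target. Therefore
$\pi_W$ does not occur there, and $F_W$ occurs only as an isolated
vertex, that is, only in $U_1$. In $\star$, each vertex $\pi_W$ is
joined to the two ground vertices and to nothing else. The weights
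factorize by Fubini's theorem, and these vertices produce the
Weyl--Moyal product.

For the third part we use the reflection $z\mapsto-\bar z$, which
changes the sign of every angle form. Consider a graph with $n$ aerial
vertices. If it has two ground vertices, exchanging them multiplies the
weight by $(-1)^n$. If it has one ground vertex, there are $2n-1$ edges
and the orientation changes by $(-1)^n$. If it has none, there are
$2n-2$ edges and the orientation changes by $(-1)^{n-1}$. In the last
two cases the weight thus vanishes unless $n$ is odd. So changing the
sign of $\nu$ in the formulas above reverses $\star$ and fixes
$\mathsf{A}$ and $\nu R$. As $\bar\nu=-\nu$, this is the claim.
\end{proof}

\begin{lemma}\label{lem:lift}
Every isomorphism $(\varphi,a,\omega)\colon\fF\to\fF'$ determines an
isomorphism $(\Phi,\gamma,\omega)\colon\sQ(\fF)\to\sQ(\fF')$ such that,
modulo $\lambda$, the map $\Phi$ is the transport by $\varphi$ and
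$\nu\gamma=a$. It is Hermitian if all data are real.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Q} we may assume that $\omega=0$ and that the linear
part of $\varphi$ is the identity. Then $\varphi_t=\id+t(\varphi-\id)$
is an invertible fibre map over $B\times[0,1]$. Pull $\fF$ back to
$B\times[0,1]$ and transform it by $(\varphi_t,ta,0)$. The resulting
family restricts to $\fF$ at $t=0$ and to $\fF'$ at $t=1$. Its parallel
transport in the direction of $t$ is the transport $\Phi^0_t$ by
$\varphi_t$.

Now quantize this family. The covariant derivative in the direction of
$t$ differs from the classical one by a series of fibrewise differential
operators which is divisible by $\lambda$. Its parallel transport
$\Phi_t$ therefore exists: if we write $\Phi_t=\Phi^0_tS_t$, then
$S_t=\id+O(\lambda)$ is obtained by one integration in each order. The
covariant derivative is a derivation, so $\Phi_t$ is an algebra
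isomorphism.

After transport by $\Phi_t^{-1}$ the product is independent of $t$, and
the connection and curvature take the form
\[
 \sD_t+dt\,\partial_t,\qquad R_t+dt\wedge r_t,
 \qquad\text{where }\nu r_t\equiv a\pmod\lambda .
\]
The components along $dt$ of the two axioms read
\[
 \partial_t\sD_t=[r_t,\cdot],\qquad\partial_tR_t=\sD_tr_t .
\]
With $\gamma_t=\int_0^tr_\tau\,d\tau$ they integrate to
$\sD_t=\sD_0+[\gamma_t,\cdot]$ and
$R_t=R_0+\sD_0\gamma_t+\frac12[\gamma_t,\gamma_t]$. Hence
$(\Phi_1,\gamma_1,0)$ is the required isomorphism. For real data the
family over $B\times[0,1]$ is Hermitian, so $\Phi_t$ and $\nu r_t$ are
real.
\end{proof}

For the converse we use the filtered Goldman--Millson theorem
\cite[Thm.~1.1]{DR}. Consider a filtered $L_\infty$-morphism between
differential graded Lie algebras with complete filtrations starting in
degree one. If its linear term is a quasi-isomorphism on every step of
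the filtrations, then it induces a bijection on gauge classes of
Maurer--Cartan elements.

\begin{lemma}\label{lem:reflect}
If $\sQ(\fF)\cong\sQ(\fF')$, then $\fF\cong\fF'$.
\end{lemma}

\begin{proof}
Let $(\Phi,\gamma,\omega)$ be an isomorphism. Let $\varphi$ and $a$ be
the fibre map and the one-form given by $\Phi$ and $\nu\gamma$ at
$\lambda=0$. We transform $\fF$ by $(\varphi,a,\omega)$ and use
Lemma~\ref{lem:lift}. This reduces the claim to the case where both
families live on the same bundle, $\Phi=\id+O(\lambda)$, $\gamma$ has no
pole and $\omega=0$.

Let $\mathfrak g$ and $\mathfrak h$ be the spaces of forms on $B$ of
level at least one, with values in fibrewise polyvector fields and
polydifferential operators respectively. Their filtrations by level are
complete. Twist the differentials by $\fF$ and $\sQ(\fF)$, and twist $U$
by $\alpha$. We get a filtered $L_\infty$-morphism
$\mathfrak g\to\mathfrak h$, which is globally defined for the same
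reason as $\sQ$. On the associated graded spaces the differentials are
zero and the Hochschild differential, and the linear term is $U_1$. So
the theorem applies.

The Maurer--Cartan element $\alpha'-\alpha$ of $\mathfrak g$ is mapped
to the difference of $\sQ(\fF')$ and $\sQ(\fF)$. This difference is
gauge equivalent to zero, because $\log\Phi$ and $\gamma$ have level at
least one. Hence $\alpha'-\alpha$ is gauge equivalent to zero. The gauge
group of $\mathfrak g$ is generated by exponentials of fibrewise vector
fields divisible by $\lambda$ and by the transformations
$\fF\mapsto\fF^b$ with $b\in\lambda\Omega^1(B,\cO_E)$. Thus
$\fF\cong\fF'$.
\end{proof}

\subsection{The classification}

We recall Kontsevich's classification of star products \cite{Ko03} in
the form given to it by formal geometry, see \cite{CFT,Dolgushev,BDW}.
For every formal Poisson structure $\pi$ on $P$ there are a star product
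$\star_\pi$ and an isomorphism
\begin{equation}\label{eq:global}
 (\Phi,\gamma,0)\colon\sQ(\fJ(\pi))\longrightarrow\cJ(\star_\pi),
\end{equation}
where $\Phi=\id+O(\lambda)$ and $\gamma$ has no pole. The assignment
$\pi\mapsto\star_\pi$ is a bijection from formal Poisson structures
modulo formal diffeomorphisms to star products modulo equivalence. If
$\star$ is equivalent to $\star_\pi$, we call $\pi$ its
\textbf{Kontsevich class}. If $\pi$ does not depend on $\lambda$, then
$\star_\pi$ is the \textbf{Kontsevich star product} of $(P,\pi)$.

\begin{remark}\label{rem:canonical}
The isomorphism \eqref{eq:global} is constructed order by order
\cite[Sect.~4]{CFT}. One first chooses $\gamma$ so that the curvature in
\eqref{eq:qgauge} vanishes, and then chooses $\Phi$ to conjugate the new
connection into the canonical one. Each step applies the contracting
homotopy of the de Rham complex of the jet bundle. This homotopy is real
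and depends only on the torsion-free connection. Hence $\star_\pi$ and
\eqref{eq:global} are Hermitian for real $\pi$, and they are invariant
under all diffeomorphisms preserving $\pi$ and the connection.
\end{remark}

\begin{theorem}\label{thm:stable}
Let $\star_1$ and $\star_2$ be star products on manifolds $P_1$ and
$P_2$. They are stably isomorphic if and only if their Kontsevich
classes $\pi_1$ and $\pi_2$ are Morita equivalent. The same submersions
$f_i\colon B\to P_i$ can be used on both sides.
\end{theorem}

\begin{proof}
By \eqref{eq:global} and Lemma~\ref{lem:Q} we have
\begin{equation}\label{eq:Qstable}
 f_i^*\cJ(\star_i)\otimes\cW(W_i)\;\cong\;
 \sQ\big(f_i^*\fJ(\pi_i)\times W_i\big).
\end{equation}
By Lemmas~\ref{lem:lift} and \ref{lem:reflect}, the right hand sides for
$i=1,2$ are isomorphic if and only if \eqref{eq:classicalstable} holds.
Now apply Proposition~\ref{prop:classical}.
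\end{proof}

Together with Proposition~\ref{prop:Xu} this gives the analogue of the
Brown--Green--Rieffel theorem.

\begin{corollary}\label{cor:BGR}
Two integrable Poisson manifolds are Morita equivalent in the sense of
Xu if and only if their Kontsevich star products are stably isomorphic.
\end{corollary}

\section{Bimodules and Morita invariants}\label{sec:HC}

Stable isomorphism involves jets and an auxiliary manifold. We now draw
conclusions about the star product algebras alone.

\subsection{Harish-Chandra bimodules}

\begin{definition}
Let $A=(C^\infty(P)[[\lambda]],\star)$. A Harish-Chandra bimodule is an
$A$-bimodule $\cE$ over $\C[[\lambda]]$ which is finitely generated and
projective as a right module and satisfies $hx-xh\in\lambda\cE$ for all
$h\in A$ and $x\in\cE$. These bimodules form a monoidal category
$\HC(A)$ under $\otimes_A$.
\end{definition}

The quotient $\cE/\lambda\cE$ is the space of sections of a vector
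bundle $V(\cE)$ on $P$. The operators $\nu^{-1}[h,\cdot]$ induce a flat
contravariant connection on it, see \cite{BW04}. Thus $V(\cE)$ is a
\textbf{Poisson vector bundle}, and we say that $\cE$ quantizes it.

For a tight family $\cA$ over $B$ we define $\HC(\cA)$ in the same way,
with two additions. The scalars are now $C^\infty(B)[[\lambda]]$, and
each bimodule $M$ carries a connection $\nabla$ which satisfies the
Leibniz rule for both actions and
\begin{equation}\label{eq:curv}
 \nabla^2m=\nu^{-1}[\nu R,m].
\end{equation}
Morphisms commute with the connections. The tensor product connection
again satisfies \eqref{eq:curv}, so $\HC(\cA)$ is monoidal. We write
$V(M)$ for the vector bundle on $B$ with sections $M/M\fm$.

An isomorphism $(\Phi,\gamma,\omega)$ of tight families induces a
monoidal equivalence: transport the actions by $\Phi$ and replace
$\nabla$ by $\nabla+\nu^{-1}[\nu\gamma,\cdot]$. The pole of $\gamma$
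does no harm because only commutators occur, and $\omega$ drops out of
\eqref{eq:curv}. Neither statement holds for one-sided modules.

Suppose that $\cA=\sQ(\fF)$. Give $y$ degree one and $\lambda$ degree
two, and let $\cA_{(k)}$ consist of the series of degree at least $k$.
The term $U_n(\pi^n)$ contains at most $2n$ derivatives, so this is a
complete algebra filtration. It defines the $\fm$-adic topology of
$\cO_E$, and $\cA_{(1)}=\fm$. In particular, idempotent matrices lift
from $C^\infty(B)$ to $\cA$. Also, a map of finitely generated
projective modules is invertible if it is invertible modulo $\fm$.

\begin{lemma}\label{lem:continuity}
Let $\cA=\sQ(\fF)$ and $M\in\HC(\cA)$, and put $M_{(k)}=M\cA_{(k)}$.
This filtration is complete, $M/M_{(k)}$ is the space of sections of a
vector bundle on $B$, and $\cA_{(k)}M\subseteq M_{(k)}$.
\end{lemma}

\begin{proof}
The first two claims follow by writing $M=p\cA^n$ with an idempotent
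$p$. Let $y^1,\dots,y^r$ generate the sections of $E^*$. Then
$\cA_{(k)}=\sum_iy^i\star\cA_{(k-1)}+\lambda\cA_{(k-2)}$, where
$\cA_{(l)}=\cA$ for $l\le0$. Since
$y^iM\subseteq My^i+\lambda M\subseteq M_{(1)}$, the last claim follows
by induction.
\end{proof}

\subsection{Three equivalences}

Each of the next three functors has the form $N\mapsto N\otimes_SS'$ for
an inclusion of algebras $S\subseteq S'$. Its monoidal structure is the
canonical isomorphism
$(N\otimes_SS')\otimes_{S'}(N'\otimes_SS')\cong
(N\otimes_SN')\otimes_SS'$.

\begin{lemma}\label{lem:jets}
For $A=(C^\infty(P)[[\lambda]],\star)$ and $\cJ=\cJ(\star)$, the functor
$\cE\mapsto\cE\otimes_A\cJ$ is a monoidal equivalence
$\HC(A)\to\HC(\cJ)$. Its inverse takes parallel sections.
\end{lemma}

\begin{proof}
Write $\cE=pA^n$. The left action is a homomorphism
$\ell=\sum_k\lambda^k\ell_k\colon A\to pM_n(A)p$ with $\ell_0(h)=hp_0$.
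We show by induction that $\ell_k$ is a differential operator. From
$\ell(h)=p\star\ell(h)=\ell(h)\star p$ we see that $(1-p_0)\ell_k$ and
$\ell_k(\cdot)(1-p_0)$ are differential. Multiplicativity then shows
that
\[
 \ell_k(hh')-h\,\ell_k(h')-\ell_k(h)\,h'
\]
is bidifferential. So the commutators of $\ell_k$ with multiplication
operators are differential operators of bounded order, and $\ell_k$ is
differential. Therefore $\ell$ prolongs to jets. This makes
$\cE\otimes_A\cJ=j(p)\cJ^n$ an object of $\HC(\cJ)$ with space of
parallel sections $\cE$.

Conversely, let $M\in\HC(\cJ)$ and $\cE=\ker\nabla$. The connection is
flat. Filter $M/\lambda M$ by the degree in $y$. The leading part of
$\nabla$ is then the Koszul differential $-dx^i\,\partial/\partial y^i$.
Hence the de Rham complex of $M/\lambda M$ has cohomology only in degree
zero, where evaluation at $y=0$ identifies it with the sections of
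$V(M)$. As $M$ is $\lambda$-adically complete and torsion free, every
section of $V(M)$ lifts to $\cE$.

Choose an idempotent $p\in M_n(A)$ lifting $V(M)$, and lift the
surjection of $pA^n$ onto the sections of $V(M)$ to a right linear map
$pA^n\to\cE$. Its extension $j(p)\cJ^n\to M$ is invertible modulo $\fm$,
and hence invertible. It respects the connections, so $pA^n\cong\cE$ and
$M=\cE\otimes_A\cJ$. Since $\lambda M\cap\cE=\lambda\cE$, we have
$\cE\in\HC(A)$.

The left action of $\cJ$ on $M$ is continuous by \eqref{eq:global} and
Lemma~\ref{lem:continuity}. The $C^\infty(P)$-span of $j(A)$ is dense in
$\cJ$. So this action is the prolonged one. For the same reason, every
bimodule map between spaces of parallel sections extends to a morphism
in $\HC(\cJ)$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\cA=\sQ(\fF)$ be a family over $P$, and let $f\colon B\to P$ be a
surjective submersion with 1-connected fibres. Then
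$f^*\colon\HC(\cA)\to\HC(f^*\cA)$ is a monoidal equivalence.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:continuity} the actions on a bimodule are inverse
limits of vector bundle maps, so pull-back is defined. Let
$M\in\HC(f^*\cA)$. For a vector field $Y$ tangent to the fibres of $f$,
the operator $\sD_Y$ only differentiates coefficients, and
$\iota_Yf^*R=0$. So the operators $\nabla_Y$ preserve the filtration and
define on each $M/M_{(k)}$ a flat connection along the fibres.

The fibres are 1-connected. Parallel transport from local sections of
$f$ therefore identifies $M/M_{(k)}$ with the sections of $f^*N_k$, for
a vector bundle $N_k$ on $P$. The maps $N_{k+1}\to N_k$ are surjective.
Hence the $\cA$-bimodule
\[
 N=\{m\in M\mid\nabla_Ym=0\text{ for all such }Y\}
 =\varprojlim\Gamma(N_k)
\]
surjects onto $\Gamma(N_1)$. As in the previous proof, choose an
idempotent $p\in M_n(\cA)$ lifting $N_1$ and a right linear lift
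$p\cA^n\to N$. Its extension $p(f^*\cA)^n\to M$ is invertible and
commutes with the derivatives along the fibres. Thus $N\cong p\cA^n$ and
$M=f^*N$. Also $\lambda M\cap N=\lambda N$.

If $X$ is a projectable vector field on $B$, then $[Y,X]$ is tangent to
the fibres. So \eqref{eq:curv} gives $\nabla_Y\nabla_Xm=0$ for $m\in N$.
Hence the connection descends and $N\in\HC(\cA)$. The construction of
$N$ is functorial and inverse to $f^*$.
\end{proof}

\begin{lemma}\label{lem:weyl}
Let $\cA=\sQ(\fF)$ and $\cA'=\cA\otimes\cW(W)$. Then $N\mapsto N[[w]]$
is a monoidal equivalence $\HC(\cA)\to\HC(\cA')$.
\end{lemma}

\begin{proof}
Let $M\in\HC(\cA')$ and let $M^0$ be the centralizer in $M$ of the
linear functions $w^i$. Consider the operators
\[
 \hat w^i(m)=\tfrac12(w^im+mw^i),\qquad\delta^i(m)=\nu^{-1}[w^i,m].
\]
The relation $[w^i,w^j]=\nu\sigma^{ij}$ gives
$[\hat w^i,\hat w^j]=0=[\delta^i,\delta^j]$ and
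$[\delta^i,\hat w^j]=\sigma^{ij}$. Lemma~\ref{lem:continuity} applies to
$\cA'=\sQ(\fF\times W)$. It shows that $\hat w^i$ raises the filtration
and that $\delta^i$ lowers it by at most one. For $m\in M^0$ we have
$\hat w^\alpha m=mw^\alpha$. So Lemma~\ref{lem:taylor} gives
$M=M^0[[w]]$ as bimodules, together with a projection
$\Pi\colon M\to M^0$ of $\cA$-bimodules which is the identity modulo
$M_{(1)}$.

A projective right module is determined by its reduction modulo $\fm$.
We may therefore write $M=p\cA'^n$ with $p\in M_n(\cA)$. The map
\[
 \sum_\alpha x_\alpha w^\alpha\longmapsto
 \sum_\alpha\Pi(x_\alpha)\,w^\alpha,\qquad x_\alpha\in p\cA^n,
\]
is a right linear endomorphism of $M$ which is the identity modulo
$\fm$. It is invertible, and so $\Pi\colon p\cA^n\to M^0$ is an
isomorphism. Moreover $\lambda M\cap M^0=\lambda M^0$. The connection
preserves $M^0$ because the connection of $W$ is linear, and $F_W$
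commutes with $M^0$. Hence $M^0\in\HC(\cA)$, and $M\mapsto M^0$ is the
inverse functor.
\end{proof}

\subsection{The monoidal equivalence}

Let $V$ be a Poisson vector bundle on $(P,\pi)$ and let $f\colon B\to P$
be a submersion. Then $f^*V$ is a representation of the Lie algebroid
$f^!L_\pi$: the element $(X,f^*dh)$ acts on pulled back sections by the
contravariant derivative along $dh$. For a Morita equivalence,
$e^\omega$ identifies the two Lie algebroids on $B$ at $\lambda=0$. We
say that Poisson vector bundles $V_1$ and $V_2$ \textbf{correspond} if
$f_1^*V_1\cong f_2^*V_2$ as representations. Descent along the fibres
makes this a bijection of isomorphism classes, as observed by Ginzburg
\cite{Ginzburg}.

\begin{theorem}\label{thm:monoidal}
Let $A_1$ and $A_2$ be star product algebras whose Kontsevich classes
are related by a Morita equivalence. Then there is a
$\C[[\lambda]]$-linear monoidal equivalence
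\[
 \Theta\colon\HC(A_1)\longrightarrow\HC(A_2)
\]
such that $V(\cE)$ and $V(\Theta\cE)$ correspond for every $\cE$. This
applies in particular to the Kontsevich star products of any two Poisson
manifolds which are Morita equivalent in the sense of Xu.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:jets}, the isomorphism \eqref{eq:global}, and
Lemmas~\ref{lem:descent} and \ref{lem:weyl}, we have monoidal
equivalences
\[
 \HC(A_i)\simeq\HC\big(\sQ(\fJ(\pi_i))\big)
 \simeq\HC\big(\sQ(f_i^*\fJ(\pi_i))\big)
 \simeq\HC\big(\sQ(f_i^*\fJ(\pi_i)\times W_i)\big).
\]
Proposition~\ref{prop:classical} and Lemma~\ref{lem:lift} identify the
categories on the right for $i=1,2$. This defines $\Theta$. If $M$ is
the bimodule over $B$ obtained from $\cE$, then
\begin{equation}\label{eq:V}
 f_1^*V(\cE)\cong V(M)\cong f_2^*V(\Theta\cE).
\end{equation}

It remains to compare the representations, for which we work modulo
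$\lambda$. If the vector part of $u(X,f)$ is tangent to the zero section
$z$, then $\nabla_X+\nu^{-1}[f,\cdot]$ induces an operator on $V(M)$.
This operator depends only on $X$ and on the linear term of $f$. We thus
get an action of the sections of $z^!L_\fG$, where $\fG$ is the
underlying Hamiltonian family. For $\fG=f_i^*\fJ(\pi_i)\times W_i$ we
have $z^!L_\fG=f_i^!L_{\pi_i}$. Taking for $f$ the jet of a function on
$P_i$, and applying the operator to parallel sections, shows that the
action is the pulled back representation. By \eqref{eq:ugauge} and
Lemma~\ref{lem:lift}, the action is respected by quantized isomorphisms.
The one-forms $a$ in the proofs of Lemma~\ref{lem:split} and
Proposition~\ref{prop:classical} vanish on the zero section, so the
induced identification of the Lie algebroids is the one given by
$\omega$.
\end{proof}

\begin{corollary}
In this situation a Poisson vector bundle on $P_1$ can be quantized to
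an $A_1$-bimodule if and only if the corresponding bundle on $P_2$ can
be quantized to an $A_2$-bimodule. The isomorphism classes of their
quantizations are in bijection.
\end{corollary}

The objects of rank one in $\HC(A)$ are the self-equivalence bimodules
which induce the identity on $P$, see \cite{BW04}. We call the group of
their classes the \textbf{diagonal part} of the Picard group $\Pic(A)$.
By \eqref{eq:V} the functor $\Theta$ preserves ranks.

\begin{corollary}
The diagonal parts of $\Pic(A_1)$ and $\Pic(A_2)$ are isomorphic.
\end{corollary}

\subsection{Positivity and covariance}

Let $A$ be a Hermitian star product algebra. A \textbf{Hermitian
Harish-Chandra bimodule} is an object $\cE$ of $\HC(A)$ with a strongly
non-degenerate and completely positive $A$-valued inner product, for
which the left action is a $^*$-representation. An inner product on a
finitely generated projective $A$-module is strongly non-degenerate and
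completely positive if and only if its classical limit is a positive
definite fibre metric \cite{BW05a,BW05b}. If a group $G$ acts on $A$ by
$^*$-automorphisms, we put $H=\C[G]$. The bimodule is
\textbf{$H$-covariant} if it carries an action of $G$ compatible with
both module structures and with the inner product. The isometry classes
of such bimodules of rank one form the diagonal part of the
$H$-covariant strong Picard group $\Pic^{\mathrm{str}}_H(A)$ of
\cite{JW}.

\begin{theorem}\label{thm:strong}
Let a Lie group $G$ act properly on $P_1$, $P_2$ and $B$. Suppose that
the maps $f_i$ of a Morita equivalence are equivariant and that $\pi_1$,
$\pi_2$, $\psi$ and $\omega$ are real and invariant. Let $A_i$ be the
Hermitian star product algebra of $\star_{\pi_i}$, constructed with an
invariant connection. Then $\Theta$ can be chosen so that it induces a
monoidal equivalence of the categories of $H$-covariant Hermitian
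Harish-Chandra bimodules, which preserves isometries in both directions.
In particular, the diagonal parts of $\Pic^{\mathrm{str}}_H(A_1)$ and
$\Pic^{\mathrm{str}}_H(A_2)$ are isomorphic.
\end{theorem}

\begin{proof}
The only choices made in Section~\ref{sec:classical} are linear
connections and a horizontal distribution. Since the actions are proper,
they can be taken invariant. The radial homotopies are real and
equivariant. So the isomorphism \eqref{eq:classicalstable} is real and
equivariant. The proof of Lemma~\ref{lem:lift} involves no choices.
Together with Remark~\ref{rem:canonical}, this shows that all
isomorphisms of tight families used for $\Theta$ are Hermitian and
equivariant. The functors of Lemmas~\ref{lem:jets}--\ref{lem:weyl} and
their inverses are canonical. Hence every step carries compatible
$G$-actions to compatible $G$-actions.

Over a Hermitian tight family, we consider inner products for which the
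left action is a $^*$-representation and
\[
 \sD\langle m,n\rangle
 =\langle\nabla m,n\rangle+\langle m,\nabla n\rangle .
\]
Hermitian isomorphisms preserve this condition, since
$\bar\gamma=-\gamma$. For each of the three functors
$N\mapsto N\otimes_SS'$, an inner product on $N$ extends by
\[
 \langle m\otimes s,n\otimes s'\rangle=\bar s\,\langle m,n\rangle\,s'.
\]
Conversely, an inner product on $N\otimes_SS'$ takes values in $S$ on
$N$. Indeed, the inner product of two parallel sections is parallel. The
same holds for sections parallel along the fibres of $f$. Finally, if
$m$ and $n$ commute with the real elements $w^i$, then
\[
 w^i\langle m,n\rangle=\langle mw^i,n\rangle
 =\langle m,w^in\rangle=\langle m,n\rangle w^i .
\]
Thus inner products on $\cE$ and on $\Theta\cE$ are in bijection,
compatibly with tensor products, isometries and $G$-actions. Their
classical limits agree under \eqref{eq:V}. As both $f_i$ are surjective,
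one is positive definite if and only if the other is.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Symplectic manifolds]
The Kontsevich class of a symplectic star product is the inverse of a
formal symplectic form $\omega_i$. Suppose that $P_1$ and $P_2$ have the
same fundamental group $\Gamma$. Then
$B=(\tilde P_1\times\tilde P_2)/\Gamma$ with
$\omega=f_1^*\omega_1-f_2^*\omega_2$ is a Morita equivalence.
Conversely, the maps $f_i$ of any Morita equivalence induce isomorphisms
of fundamental groups. So symplectic star products are classified up to
stable isomorphism by the fundamental group, just as symplectic
manifolds are in \cite{Xu91}. When $P_2$ is a point,
\eqref{eq:introstable} is a stable form of Fedosov's description of a
star product by a Weyl algebra bundle \cite{Fedosov}.
\end{example}

\begin{example}[Gauge transformations]
Let $B=P_1=P_2$ and $f_1=f_2=\psi=\id$. Then \eqref{eq:morita} says that
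$\pi_1$ is the gauge transform of $\pi_2$ by $\omega$. By \cite{BDW},
ordinary Morita equivalence of star products is, up to diffeomorphisms
and equivalences, the case $\omega=2\pi\lambda\beta$ with a form $\beta$
of integral class. It therefore implies stable isomorphism. This locates
the two theories inside one relation. Ordinary Morita equivalence comes
from integral forms of order $\lambda$ on a fixed manifold, while Xu's
equivalence comes from forms of order zero on a common total space $B$.
Theorem~\ref{thm:monoidal} holds for all of them, with no condition on
the periods.
\end{example}

\begin{example}[Hamiltonian actions]
Let a 1-connected Lie group $G$ act freely and properly on a symplectic
manifold $M$, with an equivariant momentum map $J$ whose non-empty
fibres are 1-connected. Then $M/G\leftarrow M\to J(M)$ is a Morita
equivalence. Here the open set $J(M)\subseteq\mathfrak g^*$ carries the
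linear Poisson structure of the appropriate sign. By
Theorem~\ref{thm:monoidal}, the monoidal category of Harish-Chandra
bimodules over the Kontsevich star product of $M/G$ depends only on
$\mathfrak g$ and on the image of $J$.
\end{example}

\begin{remark}
Theorem~\ref{thm:stable} is an equivalence, but we do not claim a
converse of Theorem~\ref{thm:monoidal}. Bimodules of finite rank see
only the finite-dimensional representations of the cotangent Lie
algebroid. We have also not shown that $\Theta$ is compatible with the
composition of Morita equivalences. This would give an action of the
Picard groupoid of Poisson manifolds on the categories $\HC(A)$, in the
spirit of the actions studied in \cite{JW}.
\end{remark}

\begin{thebibliography}{99}
\footnotesize

\bibitem{BGR}
{\sc Brown, L.~G., Green, P., Rieffel, M.~A.:}
{\em Stable isomorphism and strong Morita equivalence of
$C^*$-algebras}. Pacific J. Math. {\bf 71} (1977), 349--363.

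\bibitem{BCWZ}
{\sc Bursztyn, H., Crainic, M., Weinstein, A., Zhu, C.:}
{\em Integration of twisted Dirac brackets}.
Duke Math. J. {\bf 123} (2004), 549--607.

\bibitem{BDW}
{\sc Bursztyn, H., Dolgushev, V., Waldmann, S.:}
{\em Morita equivalence and characteristic classes of star products}.
J. Reine Angew. Math. {\bf 662} (2012), 95--163.

\bibitem{BOW}
{\sc Bursztyn, H., Ortiz, I., Waldmann, S.:}
{\em Morita equivalence of formal Poisson structures}.
Int. Math. Res. Not. (2022), arXiv:2006.10240.

\bibitem{BR}
{\sc Bursztyn, H., Radko, O.:}
{\em Gauge equivalence of Dirac structures and symplectic groupoids}.
Ann. Inst. Fourier {\bf 53} (2003), 309--337.

\bibitem{BW04}
{\sc Bursztyn, H., Waldmann, S.:}
{\em Bimodule deformations, Picard groups and contravariant
connections}. K-Theory {\bf 31} (2004), 1--37.

\bibitem{BW05a}
{\sc Bursztyn, H., Waldmann, S.:}
{\em Completely positive inner products and strong Morita equivalence}.
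Pacific J. Math. {\bf 222} (2005), 201--236.

\bibitem{BW05b}
{\sc Bursztyn, H., Waldmann, S.:}
{\em Hermitian star products are completely positive deformations}.
Lett. Math. Phys. {\bf 72} (2005), 143--152.

\bibitem{CPTVV}
{\sc Calaque, D., Pantev, T., To\"en, B., Vaqui\'e, M., Vezzosi, G.:}
{\em Shifted Poisson structures and deformation quantization}.
J. Topol. {\bf 10} (2017), 483--584.

\bibitem{CFT}
{\sc Cattaneo, A.~S., Felder, G., Tomassini, L.:}
{\em From local to global deformation quantization of Poisson
manifolds}. Duke Math. J. {\bf 115} (2002), 329--352.

\bibitem{Dolgushev}
{\sc Dolgushev, V.:}
{\em Covariant and equivariant formality theorems}.
Adv. Math. {\bf 191} (2005), 147--177.

\bibitem{DR}
{\sc Dolgushev, V., Rogers, C.~L.:}
{\em A version of the Goldman--Millson theorem for filtered
$L_\infty$-algebras}. J. Algebra {\bf 430} (2015), 260--302.

\bibitem{Fedosov}
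{\sc Fedosov, B.~V.:}
{\em A simple geometrical construction of deformation quantization}.
J. Differential Geom. {\bf 40} (1994), 213--238.

\bibitem{FM17}
{\sc Frejlich, P., M\u{a}rcu\c{t}, I.:}
{\em The normal form theorem around Poisson transversals}.
Pacific J. Math. {\bf 287} (2017), 371--391.

\bibitem{FM18}
{\sc Frejlich, P., M\u{a}rcu\c{t}, I.:}
{\em On dual pairs in Dirac geometry}.
Math. Z. {\bf 289} (2018), 171--200.

\bibitem{Ginzburg}
{\sc Ginzburg, V.~L.:}
{\em Grothendieck groups of Poisson vector bundles}.
J. Symplectic Geom. {\bf 1} (2001), 121--169.

\bibitem{JW}
{\sc Jansen, S., Waldmann, S.:}
{\em The $H$-covariant strong Picard groupoid}.
J. Pure Appl. Algebra {\bf 205} (2006), 542--598.

\bibitem{Ko01}
{\sc Kontsevich, M.:}
{\em Deformation quantization of algebraic varieties}.
Lett. Math. Phys. {\bf 56} (2001), 271--294.

\bibitem{Ko03}
{\sc Kontsevich, M.:}
{\em Deformation quantization of Poisson manifolds}.
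Lett. Math. Phys. {\bf 66} (2003), 157--216.

\bibitem{Landsman}
{\sc Landsman, N.~P.:}
{\em Quantized reduction as a tensor product}.
In: Quantization of Singular Symplectic Quotients, 137--180.
Birkh\"auser, Basel, 2001.

\bibitem{Losev}
{\sc Losev, I.:}
{\em Finite-dimensional representations of $W$-algebras}.
Duke Math. J. {\bf 159} (2011), 99--143.

\bibitem{Safronov}
{\sc Safronov, P.:}
{\em Poisson--Lie structures as shifted Poisson structures}.
Adv. Math. {\bf 381} (2021), 107633.

\bibitem{Severa}
{\sc \v{S}evera, P.:}
{\em On deformation quantization of Dirac structures}.
Preprint math/0511403 (2005).

\bibitem{Takeuchi}
{\sc Takeuchi, M.:}
{\em $\sqrt{\text{Morita}}$ theory}.
J. Math. Soc. Japan {\bf 39} (1987), 301--336.

\bibitem{Vorobjev}
{\sc Vorobjev, Y.:}
{\em Coupling tensors and Poisson geometry near a single symplectic
leaf}. Banach Center Publ. {\bf 54} (2001), 249--274.

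\bibitem{Weinstein}
{\sc Weinstein, A.:}
{\em The local structure of Poisson manifolds}.
J. Differential Geom. {\bf 18} (1983), 523--557.

\bibitem{Xu91}
{\sc Xu, P.:}
{\em Morita equivalence of Poisson manifolds}.
Commun. Math. Phys. {\bf 142} (1991), 493--509.

\bibitem{Xu04}
{\sc Xu, P.:}
{\em Momentum maps and Morita equivalence}.
J. Differential Geom. {\bf 67} (2004), 289--333.

\end{thebibliography}

\end{document}
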